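# Pólya's conjecture for the Neumann Laplacian in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pólya's conjecture for the Neumann Laplacian on every open set of finite measure in all sufficiently large dimensions. More precisely, we show that at every energy the counting function exceeds its semi-classical value by a multiple of the heat content of the set. For smooth sets this remainder has the order of the second Weyl term, both in the energy and in the dimension. The main step is to show that the counting function of a regularized operator is homogeneous under small dilations, up to an error much smaller than the boundary term.

## 1. Introduction and statement of the main results

Let $\Omega\subset\mathbb R^d$ be a non-empty open set of finite measure. We denote the min-max values of the Neumann Laplacian on $\Omega$ by
$$0=\lambda_0\le\lambda_1\le\lambda_2\le\cdots,$$
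and we write $N_\Omega(\lambda)$ for the maximal dimension of a subspace of $H^1(\Omega)$ on which $\|\nabla v\|^2\le\lambda\|v\|^2$. If the spectrum is discrete, this is the number of eigenvalues not exceeding $\lambda$. Pólya [Pól54] conjectured that the leading term in Weyl's law is a lower bound at all energies, that is,
$$N_\Omega(\lambda)\ge L^{\rm cl}_{0,d}\,|\Omega|\,\lambda^{d/2}\qquad\text{for all }\lambda>0. \tag{1.1}$$
Here $L^{\rm cl}_{0,d}=(2\pi)^{-d}\omega_d$ is the semi-classical constant and $\omega_d$ is the volume of the unit ball.

Pólya [Pól61] and Kellner [Kel66] proved (1.1) for tiling domains. It is also known for certain products [Lap97, HW26], for balls [FLPS23, FLPS26, Li26a], and for annuli and spherical shells [DS26, Li26b]. Tang and Wang [TW26] recently proved the Dirichlet counterpart for simply connected planar domains and announced the Neumann version.

For arbitrary sets, Kröger [Krö92] obtained the semi-classical constant for Riesz means of order $\gamma\ge1$, see also [Lap97]. For the counting function, which is the case $\gamma=0$, his bound gives (1.1) with an additional factor $2/(d+2)$. We refer to [FLW23, HJLW26] for further results. To the best of our knowledge, (1.1) has not been established for general domains in any dimension $d\ge2$.

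The step from $\gamma=1$ to $\gamma=0$ is obstructed by clusters of eigenvalues. Carvalho Corso, Weidl and Zeng [CWZ24] measured this effect for the shifted Coulomb Hamiltonian, see also [FHN26]. For that family the semi-classical constant is valid for $\gamma\ge1$, but fails for $\gamma=0$ in every dimension $d\ge3$. However, the excess factor is only $1+\frac3{2d}+\mathcal O(d^{-2})$, as is the one conjectured for arbitrary potentials in [GGM78]. This suggests that clustering becomes weak as the dimension grows.

The goal of this work is to prove such a statement for arbitrary sets, where clustering competes with a boundary term of favorable sign. Our main contributions are the following:

1. We prove (1.1) for all open sets of finite measure in all sufficiently large dimensions.
2. We improve (1.1) by a positive remainder of the correct order.

### 1.1. Main results (i)

**Theorem 1.1** (Pólya's conjecture in high dimensions). *There is a $d_0$ such that (1.1) holds for all $d\ge d_0$ and all non-empty open sets $\Omega\subset\mathbb R^d$ of finite measure. Moreover,*
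$$\lambda_k<4\pi^2\Big(\frac{k}{\omega_d|\Omega|}\Big)^{2/d}\qquad\text{for all }k\ge1.$$

No regularity, boundedness or connectedness of $\Omega$ is assumed. We have not computed $d_0$, and the proof gives no information in low dimensions.

### 1.2. Main results (ii)

Let $H_\Omega(t)=\int_{\mathbb R^d\setminus\Omega}e^{t\Delta}1_\Omega\,dx$ be the amount of heat that lies outside $\Omega$ at time $t$.

**Theorem 1.2** (Improved estimate). *There are absolute constants $d_0$ and $c>0$ such that for all $d\ge d_0$, all $\Omega$ as above and all $\lambda>0$,*
$$N_\Omega(\lambda)\ge L^{\rm cl}_{0,d}\,\lambda^{d/2}\big(|\Omega|+c\,H_\Omega(d/\lambda)\big).$$

Since $H_\Omega$ is positive and continuous, Theorem 1.1 follows at once.

**Remark 1.3.** For smooth bounded sets one has $H_\Omega(t)\sim\sqrt{t/\pi}\,|\partial\Omega|$ as $t\to0$. Moreover, $\sqrt d\,L^{\rm cl}_{0,d}$ is comparable to $L^{\rm cl}_{0,d-1}$. Hence, as $\lambda\to\infty$, the remainder is at least an absolute multiple of the second Weyl term $\frac14L^{\rm cl}_{0,d-1}|\partial\Omega|\lambda^{(d-1)/2}$.

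### 1.3. Outline of the paper

If $\lambda^{-d/2}N_\Omega(\lambda)$ were constant on intervals of relative length $\mathcal O(1/d)$, then Kröger's inequality would essentially give (1.1). Proposition 2.1 is a substitute for this property, with an error much smaller than the boundary term. In Section 2 we combine it with a refinement of Kröger's trial state to prove Theorem 1.2.

The reason behind Proposition 2.1 is that, along a random plane, a high-dimensional set looks almost like a cylinder. This is related to Laptev's argument for products [Lap97]. Comparing different scales to obtain sharp constants is also the idea of Stubbe [Stu10], who treated $\gamma\ge2$.

In Section 3 we decompose momentum space by means of random planes and prove resolvent bounds that do not depend on the size of $\Omega$. For this we use a variant of Mourre's method [Mou81, JMP84]. In Section 4 we prove Proposition 2.1. Auxiliary calculations are collected in the appendices.

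## 2. On the lower bound for the counting function

### 2.1. Notation

By scaling it suffices to treat $\lambda=d$. We set
$$P=1_\Omega,\quad Q=1-P,\quad p=-\mathrm i\nabla,\quad E=|p|^2-d,\quad \Pi_t=1_{\{E\le t\}}.$$
The letter $e$ denotes a unit vector, $\mathsf z$ is a standard Gaussian vector, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Constants never depend on $d$ or $\Omega$. The symbol $o(\cdot)$ refers to $d\to\infty$ and is uniform in $\Omega$.

We use the measures
$$d\bar p=(\omega_dd^{d/2})^{-1}dp,\qquad d\bar x=\rho\,dx,\qquad \rho=L^{\rm cl}_{0,d}\,d^{d/2}.$$
The corresponding norms are $\|k\|_s$ for functions of $p$ and $\|g\|_{L^s}$ for functions of $x$. We normalize the Fourier transform so that $\int|\hat g|^2dq=\|g\|_{L^2}^2$. The Weyl term and the size of the boundary are
$$\mathsf V=\int P\,d\bar x,\qquad r=\int\min\{|q|^2,1\}\,|\hat P(q)|^2dq .$$
Since $P$ is a characteristic function,
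$$\rho H_\Omega(t)=\int(1-e^{-t|q|^2})|\hat P|^2dq=\tfrac12\,\mathbb E\|P(\cdot+\sqrt{2t}\,\mathsf z)-P\|_{L^1}\le\max\{t,1\}\,r. \tag{2.1}$$
Thus Theorem 1.2 follows from
$$N_\Omega(d)\ge \mathsf V+cr. \tag{2.2}$$

For Fourier multipliers $k,k'$ and a function $g(x)$ we have
$$\|kgk'\|_{\rm HS}^2=\int|\hat g(q)|^2\,\|k(\cdot+q)k'\|_2^2\,dq. \tag{2.3}$$
Put $[\![k]\!]=\max_{s=2,4}\sup_e(\|k\|_s+\|\partial_ek\|_s)$. If $\|g-P\|^2_{L^2}\le Cr$, the same kernel computation gives
$$\|[k,g]\|_{\rm HS}\le C[\![k]\!]\sqrt r,\qquad \|[k,g]k'\|_{\rm HS}\le C[\![k]\!]\,\|k'\|_4\sqrt r. \tag{2.4}$$

All norms of multipliers will be controlled through the weight
$$W_e(p)=1+|e\cdot p|+|E|+\frac{\sqrt d}{|p-(e\cdot p)e|}.$$
For $t\ge0$ and $d\ge d(l)$ we show in Appendix A that
$$\int_{E\le t}W_e^l\,d\bar p\le C_l(1+t)^le^{t/2},\qquad \int_{E(p)\le t,\ E(p+q)\le t}d\bar p\le e^{t/2-|q|^2/8}. \tag{2.5}$$

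### 2.2. The dilation inequality

A *cutoff* is a $1$-Lipschitz function $\chi:\mathbb R^d\to[0,1]$ with $m_\chi:=\int_{\{\chi<1\}}P\,d\bar x\le7r$. It defines the form $\mathfrak a[v]=\int_\Omega(|\nabla(\chi v)|^2-d|\chi v|^2)\,dx$ on $H^1(\mathbb R^d)$. With $\{\cdot,\cdot\}$ denoting the anticommutator,
$$\mathfrak a=\tfrac12\{E,b\}+U,\qquad U=\tfrac12\Delta b-\operatorname{div}\beta+U_0, \tag{2.6}$$
where $b=P\chi^2$, $\beta=P\chi\nabla\chi$ and $U_0=P|\nabla\chi|^2$. The functions $b-P$, $\beta$ and $U_0$ are bounded by one and vanish outside a set of measure $m_\chi$. By (2.3) and (2.5),
$$\|\Pi_tU\Pi_t\|_{\rm HS}\le Ce^{t/4}\sqrt r. \tag{2.7}$$
Let $N_\chi\le N_\Omega(d)$ be the maximal dimension of a space of functions $\chi v|_\Omega$ with $\mathfrak a[v]\le0$.

**Proposition 2.1** (Dilation inequality). *Fix $K,u_0\ge1$ and $0<\kappa\le1$. For every $\Omega$ and every cutoff $\chi$ there are a positive $d\times d$ matrix $S$ with $\operatorname{tr}S^2\le5$ and a bounded function $\Gamma_0$ with*
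$$0\le\Gamma_0\le o(1)\,Q+g,\qquad\|g\|_{L^1}=o(r),$$
*which have the following property. Let $J=(1,E,Sp)^T$ and $\mathfrak p=\kappa(1-b)+J^*\Gamma_0J$. If $0\le u\le u_0$ and $\mathfrak a+ub+\mathfrak p$ is negative definite on a subspace $\mathcal X\subset\operatorname{Ran}\Pi_{K+1}$, then*
$$(1-u/d)^{d/2}N_\chi\ge\dim\mathcal X-o(r).$$
*All error terms are uniform in $\chi$, $u$ and $\mathcal X$.*

To distinguish the dilute parts of $\Omega$ from the rest, we put $\bar P=e^{4\Delta}P$ and $\mathfrak d=\sqrt{-\log\bar P}$. By Jensen's inequality, the conditional mean of $e\cdot\mathsf z$ on an event of probability $\bar P$ is at most $\sqrt2\,\mathfrak d$. Hence $|\nabla\bar P|\le\frac12\bar P\mathfrak d$, and $\mathfrak d$ is $1$-Lipschitz. For $L\ge1$, (2.1) with $t=4$ and $t=8$ gives
$$m(L):=\int_{\mathfrak d>L}P\,d\bar x\le7r,\qquad m'(L):=\int_{\mathfrak d>L}\bar P\,d\bar x\le13r.$$

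**Proposition 2.2.** *There are absolute constants $c_1,C_1>0$ such that for all $L\ge1$, $d\ge d(L)$ and all cutoffs $\chi$,*
$$N_\chi\ge\mathsf V+c_1r-C_1\big(m_\chi+m'(L)\big).$$

### 2.3. Proving the main theorem

*Proof of Theorem 1.2.* *Step 1: sets with a large dilute part.* We claim that for every $\epsilon>0$ there is an $L(\epsilon)\ge1$ such that, for large $d$, the condition $m(L(\epsilon))\ge\epsilon r$ implies (2.2) with $c=1$.

Choose $R\ge1$ with $7R^{-2}\le\epsilon/2$. For $L\ge1$ to be fixed, put $L(\epsilon)=L+1+R$ and
$$\chi=\min\{1,(L+1-\mathfrak d)_+\},\qquad\chi'=\min\{1,(\mathfrak d-L-1)_+/R\}.$$
Proposition 2.2, applied with level $1$, gives $N_\chi\ge\mathsf V-20C_1r$.

Let $\mathfrak a'$ be the form (2.6) built from $\chi'$, and let $X=-\Pi_0\mathfrak a'\Pi_0$. Then
$$\operatorname{Tr}X=\int P\Big(\frac{2d}{d+2}\chi'^2-|\nabla\chi'|^2\Big)d\bar x\ge\frac{\epsilon r}2 .$$
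The three coefficients of $\mathfrak a'$ are bounded by $1_\Sigma$, where $\Sigma=\Omega\cap\{\mathfrak d>L\}$. By (2.3), (2.5), the positivity of the heat kernel and Hölder's inequality,
$$\|X\|^2_{\rm HS}\le C\int e^{-|q|^2/16}|\hat1_\Sigma|^2dq\le Cm(L)^{63/64}\Big(\int_\Sigma\bar P\,d\bar x\Big)^{1/64}\le Ce^{-L^2/64}r.$$
Hence $X$ has at least $(\operatorname{Tr}X)^2/\|X\|^2_{\rm HS}\ge c\epsilon^2e^{L^2/64}r$ positive eigenvalues. For large $L$ this exceeds $(20C_1+1)r$. Since $\chi\chi'=0$, the two spaces of trial functions can be added, and the claim follows.

*Step 2: the remaining sets.* Let $\epsilon>0$ be small, $L_1=L(\epsilon)$ and $L_2=L(\epsilon e^{-L_1^2})$. By Step 1 we may assume that $m(L_1)\le\epsilon r$ and $m(L_2)\le\epsilon e^{-L_1^2}r$.

Let $\mathbb P_x$ be the law of $x+\sqrt8\,\mathsf z$. Call $x\in\Omega$ good if $\mathbb P_x(\mathfrak d\le L_2)\ge\frac12e^{-L_1^2}$. If $x$ is not good and $\mathfrak d(x)\le L_1$, then $\mathbb P_x(\Omega\cap\{\mathfrak d>L_2\})\ge\frac12e^{-L_1^2}$. By Markov's inequality, the points of $\Omega$ which are not good have measure at most $3\epsilon r$.

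Let $\mathsf t$ be the standard Gaussian tail function. By the Gaussian isoperimetric inequality [Bor75], $\mathbb P_x(\mathfrak d>L_2)=\mathsf t(y)$ implies $\mathbb P_x(\mathfrak d>L_2+\sqrt8R)\le\mathsf t(y+R)$. As $R\to\infty$, the quotient $\mathsf t(y+R)/\mathsf t(y)$ tends to zero uniformly for $y$ bounded below. So there is an $L_3$, depending only on $\epsilon$, such that $\mathbb P_x(\mathfrak d>L_3)\le\epsilon\,\mathbb P_x(\mathfrak d>L_2)$ for all good $x$. Consequently,
$$m'(L_3)=\int P(x)\,\mathbb P_x(\mathfrak d>L_3)\,d\bar x\le3\epsilon r+\epsilon m'(L_2)\le16\epsilon r.$$
Proposition 2.2 with $\chi=1$, $L=L_3$ and $\epsilon=c_1/(32C_1)$ proves (2.2). ∎

*Proof of Proposition 2.2.* We shall choose an integer $K\ge2$ depending on $L$, and then $\kappa$ and $u_0$.

*Step 1: averaging.* Let $\theta=\theta(E)$ be smooth with $\Pi_K\le\theta\le\Pi_{K+1}$. Put
$$M=1-\tfrac12\theta(1-b)\theta,\qquad\mathcal B=M^{-1/2}\theta(\mathfrak a+\mathfrak p)\theta M^{-1/2},$$
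and define $\mathcal B_0\le\mathcal B$ by omitting $\mathfrak p$. Since $M\ge\theta b\theta$, Proposition 2.1 applies with $\dim\mathcal X$ equal to the number of eigenvalues of $\mathcal B$ below $-u$. We integrate over $[0,u_0]$ against $1-u/u_0$. With $\Phi(t)=\int_0^{t_-}\min\{u/u_0,1\}\,du$ this gives
$$\omega N_\chi\ge\operatorname{Tr}\mathcal B_--\operatorname{Tr}\Phi(\mathcal B_0)-o(r),\qquad\omega=\int\big(E_--\Phi(E)\big)\,d\bar p . \tag{2.8}$$
Here $c\le\omega\le2$ with an absolute constant $c>0$.

*Step 2: the subtracted trace.* We claim that
$$\operatorname{Tr}\Phi(\mathcal B_0)\le\mathsf V\int\Phi(E)\,d\bar p+C_K\,r/u_0. \tag{2.9}$$
Write $X\equiv X'$ if $\|X-X'\|_{\rm HS}\le C_K\sqrt r$. Let $\tilde E=\theta^2E$, $X=P\tilde EP$ and $Z=(1-b)^{1/2}\theta$. By (2.4) and (2.7) we have $\theta\mathfrak a\theta\equiv\tilde EP\equiv X$, and $(1-b)^{1/2}kP\equiv0$ whenever $[\![k]\!]\le C_K$. Moreover, $M^{-1/2}=1+Z^*Z_1Z$ with $\|Z_1\|\le1$. Therefore $Z\theta\mathfrak a\theta\equiv0$ and $\mathcal B_0\equiv X$.

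As $0\le\Phi''\le1/u_0$, expanding in the two eigenbases gives
$$\operatorname{Tr}\Phi(\mathcal B_0)\le\operatorname{Tr}\Phi(X)+\operatorname{Tr}\Phi'(X)(\mathcal B_0-X)+\|\mathcal B_0-X\|_{\rm HS}^2/u_0.$$
By Jensen's inequality the first term is at most $\mathsf V\int\Phi(E)\,d\bar p$. Put $k=u_0\Phi'(\tilde E)$. The Lipschitz bound $\|u_0\Phi'(X)P-Pk\|_{\rm HS}\le\|XP-P\tilde E\|_{\rm HS}$ shows that $u_0\Phi'(X)\equiv Pk$. It remains to check that $|\operatorname{Tr}Pk(\mathcal B_0-X)|\le C_Kr$.

The contribution of $\mathcal B_0-\theta\mathfrak a\theta$ has this size, because $PkZ^*\equiv ZPk\equiv Z\theta\mathfrak a\theta\equiv0$. Next, for multipliers with $[\![k_i]\!]\le C_K$,
$$\operatorname{Tr}Pk_1bk_2=\operatorname{Tr}Pk_1k_2-\operatorname{Tr}Pk_1(1-b)k_2P=\operatorname{Tr}Pk_1k_2+\mathcal O(r),$$
and the same holds with $P$ in place of $b$. So the contributions of $\frac12\theta\{E,b\}\theta$ and $X$ cancel up to $\mathcal O(r)$. Finally, $U$ contributes at most
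$$C_K\|U_0\|_{L^1}+C_K\int|\hat P|\big(|q|^2|\hat b|+|q||\hat\beta|\big)e^{-|q|^2/16}dq\le C_Kr.$$
This proves (2.9).

*Step 3: the trial state.* Let
$$\chi_1=e^{4\Delta}1_{\{\mathfrak d\le L\}},\qquad Y=\Pi_0+\tfrac13\Pi_0Q\Pi_0,\qquad\varrho=\chi_1Y\chi_1 .$$
By (2.1), both $1_{\{\mathfrak d\le L\}}-P$ and $\chi_1-P$ have $L^1$ norm at most $C_Lr$. With inverses of compressions taken on the range of the projection, we have
$$Y\le\big(\Pi_0(1-\tfrac13Q)\Pi_0\big)^{-1}\le(1-\tfrac13Q)^{-1}=1+\tfrac12Q .$$
Hence $\Pi_K\varrho\Pi_K\le\Pi_K(1+\frac12Q)\Pi_K\le(\Pi_KM\Pi_K)^{-1}$, and the variational principle gives
$$\operatorname{Tr}\mathcal B_-\ge-\operatorname{Tr}(\mathfrak a+\mathfrak p)\Pi_K\varrho\Pi_K. \tag{2.10}$$

We first evaluate the right side without $\Pi_K$ and $\mathfrak p$. Let $\mathsf k_0(q)$ and $\mathsf k(q)$ be the integrals of $1$ and of $d-p\cdot(p+q)$ over $\{E(p)\le0,\ E(p+q)\le0\}$ with respect to $d\bar p$. The density of $Y$ is $\rho y$, where $0\le y\le\frac43$ and $\frac43-y$ has Fourier transform $\frac13\mathsf k_0\hat P$. In particular, $\|\nabla y\|_{L^2}^2\le Cr$. With $\tilde\chi=\chi\chi_1$ and $\hat g=(\mathsf k(0)-\mathsf k)\hat P$ we obtain
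$$-\operatorname{Tr}\mathfrak a\varrho=\int P\Big(\tilde\chi^2\big(\mathsf k(0)+\tfrac13g\big)-\tilde\chi\nabla\tilde\chi\cdot\nabla y-|\nabla\tilde\chi|^2y\Big)d\bar x. \tag{2.11}$$

Let $\varphi(t)\propto(d-t^2)_+^{(d-1)/2}$ be the density of one coordinate in the ball $\{E\le0\}$. Splitting the domain of integration into two caps gives
$$\mathsf k(q)=2\int_{|q|/2}^\infty\Big(\frac{2(d-t^2)}{d+1}+t|q|\Big)\varphi(t)\,dt.$$
Since $\int_s^\infty t\varphi\,dt=\frac{d-s^2}{d+1}\varphi(s)$, differentiation yields
$$\mathsf k(0)-\mathsf k(q)=\tfrac12\int_0^{|q|}s^2\varphi(s/2)\,ds\asymp\min\{|q|^3,1\}.$$
In particular, $\|g\|^2_{L^2}\le Cr$. The triangle inequality in (2.1) gives $H_\Omega(4)\le2H_\Omega(1)$, and therefore
$$\tfrac12r\le\rho H_\Omega(1)\le\int\big(3(1-e^{-|q|^2})-(1-e^{-4|q|^2})\big)|\hat P|^2dq .$$
The last bracket is bounded and is negative for small $q\neq0$. It follows that $\int Pg\,d\bar x\ge cr$.

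Furthermore, $|\nabla\chi_1|^2\le1-\chi_1$ by the Cauchy–Schwarz inequality, and $\int P(1-\chi_1)\,d\bar x=m'(L)$. Thus $\int P(1-\tilde\chi^2+|\nabla\tilde\chi|^2)\,d\bar x\le C(m_\chi+m'(L))$. Applying the Cauchy–Schwarz inequality in (2.11), we find, with absolute constants,
$$-\operatorname{Tr}\mathfrak a\varrho\ge\mathsf V\int E_-\,d\bar p+cr-C\big(m_\chi+m'(L)\big). \tag{2.12}$$

*Step 4: truncation and penalty.* For $n\ge1$ put $1_n=\Pi_{n+1}-\Pi_n$ and $Y_n=1_n\chi_1\Pi_0$. We have $\int_{E\le0}e^{\xi\cdot p}d\bar p\le e^{|\xi|^2/2}$. By Markov's inequality with the function $t^2e^t$, the set $\{E\le0,\ 2p\cdot q+|q|^2>n\}$ has measure at most $Ce^{-n}|q|^2e^{6|q|^2}$. Since $|\hat\chi_1|^2$ contains the factor $e^{-8|q|^2}$, this gives $\|Y_n\|_{\rm HS}^2\le C_Le^{-n}r$.

For $n\ge2$ and $j\in\{n,n+1\}$ we also have
$$\|1_n\mathfrak a\Pi_j\chi_1\Pi_0\|_{\rm HS}\le C_Le^{n/4}\sqrt r.$$
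For the term $U$ this follows from (2.7). For the term $\{E,b\}$ we write $\Pi_j\chi_1\Pi_0=\Pi_1\chi_1\Pi_0+\sum_{1\le i<j}Y_i$. We then apply (2.4) to $1_nb\Pi_1=1_n[b,k]\Pi_1$, where $k$ is smooth and $\Pi_1\le k\le\Pi_2$. Summing the telescoping series over $n\ge K$, we arrive at
$$|\operatorname{Tr}\mathfrak a(\varrho-\Pi_K\varrho\Pi_K)|\le C_Le^{-K/4}r.$$

Next, write $\Pi_K\chi_1\Pi_0=\theta\chi_1\Pi_0-\theta Y_K$. Using (2.4) in the same way, we see that $(1-b)^{1/2}J\Pi_K\chi_1\Pi_0$ has Hilbert–Schmidt norm at most $C_{K,L}\sqrt r$. Hence
$$\operatorname{Tr}\mathfrak p\Pi_K\varrho\Pi_K\le C_{K,L}\,\kappa r+o(r).$$
We now choose $K$ large, then $\kappa$ small and $u_0$ large. The proposition follows from (2.8), (2.9), (2.10) and (2.12). ∎

## 3. On resolvent bounds for dissipative operators

In this section and the next, constants $C$ may depend on $K,u_0,\kappa$ and on the parameters $A,\varepsilon$ introduced below. The letter $\mathsf c$ denotes an *absolute* exponent, which may change from line to line.

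### 3.1. Smoothing the coefficients

The following lemma is proved in Appendix B.

**Lemma 3.1.** *Let $A\ge2$, $0<\varepsilon<\frac12$ and $r_1=d^\varepsilon r$. There are real Lipschitz functions $Q_1,U_1$, bounded by $Cd^2$, such that $\|\nabla Q_1\|_{L^1}+\|\nabla U_1\|_{L^1}\le Cr_1$ and*
$$\|g\|_{L^1}+\|g\|_{L^2}^2\le Cr_1\qquad\text{for }g=Q_1-Q\text{ and }g=U_1 .$$
*For some $l=l(A,\varepsilon)$, the differences $g_1=1-b-Q_1$ and $g_2=U-U_1$ satisfy*
$$\int|\hat g_i(q)|^2(1+|q|^{-A})\langle q\rangle^{-l}dq\le Cd^{-A}r. \tag{3.1}$$
*Moreover, each $\partial_j\Delta^{-1}g_i$ is a sum of at most $Cd$ terms $\partial^\alpha g$ with $|\alpha|\le2$ and $\|g\|_{L^1}\le Cd^2r$.*

### 3.2. Random sectors

Let $K_*=2(K+1+u_0)$. Fix a smooth function $h$ such that $h(t)=t$ for $t\le K_*$, and such that $\log h'$ is convex and has slope one on $[K_*+1,\infty)$. For $1\le\mu\le d/(d-u_0)$ put $E_\mu=\mu|p|^2-d$.

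Let $O_n:\mathbb R^d\to\mathbb R^2$, $n\ge1$, be uniformly distributed subject to $O_nO_n^T=1$. Let $\ell_n\ge1$ satisfy $\mathbb P(\ell_n>t)=t^{-3}$. All these variables are independent. We define
$$S^2=d^{-1}+\sum_nn^{-2}O_n^TO_n,\qquad J=(1,E_\mu,\sqrt\mu\,Sp)^T,$$
$$f=\frac1{h'(E_\mu)},\qquad f_n=\frac{e^{-\langle O_np\rangle}}{h'(E_\mu-\mu|O_np|^2)} .$$
Let $F$ be the value of $f+\sum n^{-2}f_n$ at $\mu=1$. It majorizes this sum for every $\mu$.

Fix smooth functions $\zeta,\psi,\vartheta:\mathbb R^2\to[0,1]$ supported in the disc of radius $\frac12$ around $(1,0)$. We require that $\zeta=1$ near the concentric closed disc $\mathsf D$ of radius $\frac18$, that $\psi=1$ near $\operatorname{supp}\zeta$, and that $\vartheta=1$ near $\operatorname{supp}\psi$. A prime denotes the translate centered at $(0,1)$. We write $\zeta_n(p)=\zeta(\ell_nO_np)$, and similarly for the other functions.

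We say that $n$ *captures* $p$ if $\ell_nO_np\in\mathsf D$. It captures the pair $(p,p')$ if in addition $\ell_nO_np'\in\mathsf D'$. Let $\mathsf n(p,p')$ be the first index capturing the pair. Let $\mathsf n(p)$ be the least integer such that, for every $n\ge\mathsf n(p)$, each of the ranges $1\le j<n/2$ and $n/2<j<n$ contains an index capturing $p$.

Let $\nu_n$ be the law of $\ell_nO_n^Ty$, where $y\in\mathbb R^2$ has density proportional to $\langle y\rangle^{-5}$. Let $\tilde\nu_j$ be the probability measure on the $j$-th coordinate axis with density proportional to $\langle y\rangle^{-4}$. We put
$$\nu=\frac3{\pi^2}\sum_nn^{-2}\nu_n+\frac1{2d}\sum_j\tilde\nu_j,\qquad\operatorname{osc}_ng(x)=\int|g(x+z)-g(x)|\,\nu_n(dz),$$
and define $\operatorname{osc}g$ in the same way with $\nu$. Finally, let $l_0$ be the absolute integer fixed in Lemma 3.4 below, and set
$$\mathcal E=\sum_{i=1,2}\iint\frac{|\hat g_i(q)|^2}{|q|^2}\,\langle p+q\rangle^6\langle p\rangle^6F(p+q)F(p)\,\mathsf n(p+q,p)^{l_0}\,d\bar p\,dq .$$

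**Lemma 3.2.** *Let $A\ge11l_0+2$, let $l$ be given, and let $d$ be large. There is a realization of $(\ell_n,O_n)$ such that*
$$\ell_n\le Cn^2,\qquad\sup_e\int F\,(\mathsf n\,W_e\,|J|)^l\,d\bar p\le C_l,\qquad\mathcal E\le Cd^{\mathsf c-A}r, \tag{3.2}$$
$$\|\operatorname{osc}_nQ_1\|_{L^1}+\|\operatorname{osc}_nU_1\|_{L^1}\le Cn^2d^{-1/2}r_1,\qquad\|\operatorname{osc}P\|_{L^1}\le Cr. \tag{3.3}$$

*Proof.* By Markov's inequality it suffices to bound finitely many expectations, after summing the conditions that involve $n$ with weights $n^{-2}$.

For $z$ distributed according to $\nu_n$, the total expectation of $(z\cdot q)^2$ is at most $C|q|^2/d$. This gives (3.3), since $\|g(\cdot+z)-g\|_{L^1}\le\|z\cdot\nabla g\|_{L^1}$ and $\|P(\cdot+z)-P\|_{L^1}=\int|e^{\mathrm iz\cdot q}-1|^2|\hat P|^2dq$. The same second moment bound holds for the average of the $\tilde\nu_j$.

If one index captures a point, respectively a pair, with probability $\mathsf p$, then
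$$\mathbb E\,\mathsf n(p)^l\le C_l\mathsf p^{-l-1},\qquad \mathbb E\,\mathsf n(p,p')^l\le C_l\mathsf p^{-l}.$$
These bounds persist if we condition on two of the indices, which we do for the individual terms of $F$. The moment bound in (3.2) now follows from Lemma A.1 and Hölder's inequality.

For $e=q/|q|$ we have $\langle q\rangle\le W_e(p)W_e(p+q)$. So Lemma A.1 bounds the expectation of the $p$-integral in $\mathcal E$ by $C_{l'}d^6(1+\sqrt d/|q|)^{11l_0}\langle q\rangle^{-l'}$ for any $l'$. It remains to apply (3.1). ∎

We fix such a realization, with $l$ sufficiently large. Put
$$\pi_n=\prod_{j<n}(1-\zeta_j),\qquad\phi_n=\pi_n\zeta_n,$$
so that $\sum_n\phi_n=1$ almost everywhere. The directional derivatives of order $i$ of any subproduct of $\phi_n$ are bounded by $C_in^{3i}$. We call a subproduct *long* if it contains all factors from one of the ranges $1\le j<n/2$ and $n/2<j<n$. A long subproduct vanishes, together with its derivatives, wherever $\mathsf n(p)\le n$. By (3.2), its weighted norms therefore decay faster than any prescribed power of $n$.

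### 3.3. Dissipative operators

A bounded $(d+2)\times(d+2)$ matrix function $a(x)$ is called *$\Lambda$-admissible* if
$$\operatorname{Im}a=-\Gamma(x)\mathbb 1,\qquad|a|\le\Lambda\Gamma,\qquad\nu*\Gamma\le4\Gamma$$
for a scalar function $\Gamma\ge0$, where $\Lambda\ge1$. For $0<\eta\le1$ we define
$$T=h(E_\mu)-\mathrm i\eta h'(E_\mu)+J^*aJ,\qquad D=\Gamma^{1/2}J.$$
The operator $f^{1/2}Tf^{1/2}$ is bounded and has imaginary part at most $-\eta$. Thus $T$ has the inverse $G=f^{1/2}(f^{1/2}Tf^{1/2})^{-1}f^{1/2}$, and
$$GD^*DG^*\le\operatorname{Im}G,\qquad G^*D^*DG\le\operatorname{Im}G,\qquad\|DGD^*\|\le1. \tag{3.4}$$

We compare $T$ with operators which absorb all momenta outside one sector. Let $h_n^\perp=h(E_\mu-\mu|O_np|^2)$ and
$$h_n=\vartheta_n\big(h(E_\mu)-h_n^\perp-\mathrm i\eta h'(E_\mu)\big)-\mathrm i\,\frac{1-\psi_n}{f_n},\qquad T_n=h^\perp_n+h_n+J^*aJ .$$
The inverse $G_n$ is defined with the weight $f_n$ and also satisfies (3.4). We define $G_n'$ in the same way with the primed functions. The symbols of $T$ and $T_n$ agree on $\operatorname{supp}\zeta_n$. Hence
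$$\phi G=G_n\phi+G_nJ^*[a,\phi]JG\qquad\text{for }\phi=\zeta_n\text{ and }\phi=\phi_n. \tag{3.5}$$

The operator $\zeta_n$ is convolution with a measure dominated by $C\nu_n$. The Cauchy–Schwarz inequality gives
$$|\langle v,[a,\zeta_n]v'\rangle|\le C\|(\operatorname{osc}_na)^{1/2}v\|\,\|(\operatorname{osc}_na)^{1/2}v'\| \tag{3.6}$$
as well as $\|\Gamma^{1/2}\zeta_nv\|\le Cn\|\Gamma^{1/2}v\|$. Since $\operatorname{osc}_na\le Cn^2\Lambda\Gamma$, we conclude from (3.4) and (3.5) that
$$\zeta_nGD^*=G_nD^*Z_n\qquad\text{with}\quad\|Z_n\|\le Cn^2\Lambda. \tag{3.7}$$
The same holds for the adjoint resolvents and for the primed sectors.

### 3.4. Complex translations in momentum space

We use Mourre's method in the following form.

**Lemma 3.3.** *Let $\mathcal F$ be holomorphic on an open subset of a Banach space, and locally invariant under a one-parameter group $\mathcal U_s$ of bounded operators. Let $v$ belong to this subset, let $s\mapsto\mathcal U_sv$ be of class $C^8$ with derivatives $v^{(j)}$ at zero, and put $v_\sigma=\sum_{j\le7}(-\mathrm i\sigma)^jv^{(j)}/j!$. Assume that, for $0<\sigma\le\delta\le1$, the function $\mathcal F$ is defined and bounded by $M\sigma^{-6}$ on the ball of radius $\delta\sigma$ around $v_\sigma$. Then*
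$$|\mathcal F(v)|\le M\big(\delta^{-6}+\|v^{(8)}\|\big).$$

*Proof.* By invariance, $\mathcal F'(v_\sigma)$ annihilates $\sum_{j\le7}(-\mathrm i\sigma)^jv^{(j+1)}/j!$. This vector differs from $\mathrm i\partial_\sigma v_\sigma$ only by its last term. Cauchy's estimate therefore gives $|\partial_\sigma\mathcal F(v_\sigma)|\le M\delta^{-1}\|v^{(8)}\|$. Now integrate over $(0,\delta)$. ∎

In our applications $\mathcal F$ is a trace, regarded as a function of the symbols it contains. The group is the translation $p\mapsto p+s\xi$, where
$$\xi=O_n^T(\epsilon_1,\epsilon_2)^T/\sqrt2,\qquad \epsilon_1,\epsilon_2\in\{\pm1\}.$$
It is implemented by a unitary operator which commutes with functions of $x$ and with $h_n^\perp$. Hence the traces are invariant.

We regard $G_n$ as a holomorphic function of $h_n$ and $J$, writing $J^T$ for $J^*$. For $h_n$ we use the norm
$$\sup_{p,e}f_n\big(|h_n|+|\partial_eh_n|/\langle e\cdot p_\perp\rangle\big),\qquad p_\perp=p-O_n^TO_np.$$
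In this norm $\partial_\xi^jh_n$ is bounded by $C\ell_n^{j+1}$. The vector $J$ varies in the space of all $\mathsf AJ$ with a constant matrix $\mathsf A$, normed by $|\mathsf A|$. Since $|\xi\cdot p|\le n|Sp|$, we have $\partial_\xi J=\mathsf AJ$ with $|\mathsf A|\le Cn$.

Let $\epsilon_1=1$. On $\operatorname{supp}\psi_n$ we have
$$\operatorname{Re}\partial_\xi h_n=2\mu(\xi\cdot p)h'(E_\mu)\ge c/(\ell_nf_n),$$
and elsewhere $-\operatorname{Im}h_n\ge1/f_n$. So for $\sigma\le c\ell_n^{-3}$, the Taylor polynomial of $h_n$ at $p-\mathrm i\sigma\xi$ has imaginary part at most $-c\sigma/(\ell_nf_n)$. Moreover, $\operatorname{Im}(\mathsf A^Ta\mathsf A)\le0$ if $|\mathsf A-1|\le1/(3\Lambda)$. With $\delta=cn^{-6}\Lambda^{-1}$ we obtain, on the balls in Lemma 3.3,
$$\|f_n^{-1/2}G_nf_n^{-1/2}\|\le Cn^2/\sigma, \tag{3.8}$$
uniformly in $\eta$. The same bound holds for $G_n^*$ if $\epsilon_1=-1$, for $G'_n$ if $\epsilon_2=1$, and for $(G'_n)^*$ if $\epsilon_2=-1$.

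For a multiplier $k$ and an operator $X$ with momentum kernel $X(p,p')$ we put
$$\|k\|_*^2=\sup_{e,\,j\le8}\int|\partial_e^jk|^2F\,\mathsf n^{l_0}d\bar p,\qquad X^\sharp(p,p')=\sup_{e,\,j\le8}\big|\partial_s^jX(p+se,p'+se)\big|_{s=0}.$$

**Lemma 3.4.** *For a suitable absolute $l_0$, the following bounds hold for all $\Lambda$-admissible $a$ and all $0<\eta\le1$:*
$$\|gkG_nD^*\|_{\rm HS}\le C(n\Lambda)^{\mathsf c}\|g\|_{L^2}\|k\|_*,\qquad\|gkGD^*\|_{\rm HS}\le C\Lambda^{\mathsf c}\|g\|_{L^2}\|k\|_*, \tag{3.9}$$
$$\|DGXGD^*\|^2_{\rm HS}\le C\Lambda^{\mathsf c}\iint X^\sharp(p,p')^2F(p)F(p')\,\mathsf n(p,p')^{l_0}\,dp\,dp'. \tag{3.10}$$
*The bounds (3.9) also hold for $G_n^*$ and $G^*$.*

*Proof.* *Step 1.* We apply Lemma 3.3 to $\operatorname{Tr}gkG_nk'\bar g$, where $k$ and $k'$ are additional variables with the norm $\|f_n^{1/2}\cdot\|_2$. The trace is linear in each of them, so we may normalize them. By (3.8) and (3.4),
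$$\|gkG_nD^*\|_{\rm HS}\le C(n\Lambda)^{\mathsf c}\|g\|_{L^2}\max_{j\le8}\|f_n^{1/2}\partial_\xi^jk\|_2 .$$
This gives the first bound. By (3.7) we have $gkGD^*=\sum_ngk\pi_nG_nD^*Z_n$. Since $\pi_n$ is long, the $n$-th term is at most $C(n\Lambda)^{\mathsf c}n^{-l_0/2}\|g\|_{L^2}\|k\|_*$, with $\mathsf c$ independent of $l_0$. The sum converges for large $l_0$. The adjoints are treated in the same way.

*Step 2.* Write $X=\sum_n\zeta_nX_n\zeta'_n$, where $X_n$ has the kernel $X(p,p')\prod_{j<n}(1-\zeta_j(p)\zeta'_j(p'))$. By (3.7) and (3.4),
$$\|DG\zeta_nX_n\zeta_n'GD^*\|_{\rm HS}^2\le C(n\Lambda)^{\mathsf c}\operatorname{Tr}X_n^*(\operatorname{Im}G_n)X_n(\operatorname{Im}G'_n).$$
The trace is a sum of four terms. For each of them we choose the two signs $\epsilon_1,\epsilon_2$ so that (3.8) holds for both resolvents at once. We apply Lemma 3.3 with $X_n$ and $X_n^*$ as additional variables, normed by $\|f_n^{1/2}\cdot f_n^{1/2}\|_{\rm HS}$. The kernel of $X_n$ and its derivatives vanish where $\mathsf n(p,p')<n$. So the trace is at most $C(n\Lambda)^{\mathsf c}n^{-l_0}$ times the integral in (3.10), and we can sum over $n$. ∎

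Note that these constants do not depend on $\sup\Gamma$.

## 4. On the dilation inequality

*Proof of Proposition 2.1.* Put $\mathcal K=\sum_{j\ge0}2^{-j-1}\nu^{*j}$ and
$$\Gamma_1=\mathcal K*\big(|Q_1|+|U_1|+d^{-1}1_{\{b\ne1\}}\big).$$
Then $\nu*\Gamma_1\le2\Gamma_1$. By Lemma 3.1 and (3.3), the function $g=\Gamma_1-(1+d^{-1})Q$ satisfies
$$\|g\|_{L^1}+\|g\|^2_{L^2}\le Cr_1,\qquad\text{and}\qquad\|\operatorname{osc}_n\Gamma_1\|_{L^1}\le Cn^2d^{-1/2}r_1. \tag{4.1}$$

For $|w|\le1$ with $\operatorname{Im}w<0$ we consider a rough and a smooth perturbation,
$$J^*a^{\rm ro}J=-\tfrac12\{E_\mu,1-b\}+\kappa(1-b)+\mu U+wJ^*\Gamma_1J,$$
$$J^*a^{\rm sm}J=-\tfrac12\{E_\mu,Q_1\}+\kappa Q_1+\mu U_1+wJ^*\Gamma_1J .$$
The matrix $a^{\rm sm}$ is read off directly. It is admissible with $\Lambda=C/|\operatorname{Im}w|$. To define $a^{\rm ro}$, we write $-\frac12\{E_\mu,1-b\}+\mu U$ as the form
$$\int\Big((1-b)\big(d|v|^2-\mu|\nabla v|^2\big)+\mu\beta\cdot\nabla|v|^2+\mu U_0|v|^2\Big)dx$$
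and use $|S^{-1}|\le\sqrt d$. Thus $a^{\rm ro}$ is admissible with $\Lambda=Cd^2/|\operatorname{Im}w|$.

Each coefficient $a$ below differs from a constant matrix $a_\infty$ by an integrable function. Let $T^0$ and $G^0$ be the Fourier multipliers corresponding to $a_\infty$, and define
$$\mathcal L(a)=\log\det\big((fT^0)^{-1}f^{1/2}Tf^{1/2}\big).$$
We take the branch which is continuous on the convex set $\{\operatorname{Im}a\le0\}$ and vanishes on constants. We shall show that for $0<\eta\le\eta_0:=d^{-1/6}$,
$$\big|\mu^{d/2}\mathcal L(a^{\rm ro})-\mathcal L(a^{\rm ro})|_{\mu=1}\big|\le C|\operatorname{Im}w|^{-\mathsf c}d^{-1/6}r_1. \tag{4.2}$$

*Step 1: removing the rough part.* Along the segment from $a^{\rm sm}$ to $a^{\rm ro}$, the derivative of $\mathcal L$ is $\operatorname{Tr}\mathcal VG$, where
$$\mathcal V=-\tfrac12\{E_\mu,g_1\}+\kappa g_1+\mu g_2 .$$
Define $\mathcal V_j$ by replacing $g_i$ with $\partial_j\Delta^{-1}g_i$. With $R_j=(p_j+\mathrm i)^{-1}$ and $X_j=-\mathrm iR_j^{-1}\mathcal V_jR_j^{-1}$ we have $\mathcal V=\sum_j[R_j,X_j]$. Hence
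$$\operatorname{Tr}\mathcal VG=\sum_j\operatorname{Tr}\big(GX_jG\,J^*[R_j,a]J\big).$$

Let $\gamma=\sum_{i\ge0}4^{-i}\nu^{*i}*\operatorname{osc}a$. Then $\gamma\le6\Lambda\Gamma$, $\nu*\gamma\le4\gamma$ and $\|\gamma\|_{L^1}\le Cd^2r$. The operator $R_j$ is convolution with a measure dominated by $Cd\,\nu$. Arguing as in (3.6), we obtain with $D_\gamma=\gamma^{1/2}J$ that
$$|\operatorname{Tr}\mathcal VG|\le Cd\sum_j\|D_\gamma GX_jGD_\gamma^*\|_{\rm tr}.$$
By (3.10), the Hilbert–Schmidt norms of these operators are at most $C\Lambda^{\mathsf c}\sqrt{\mathcal E}$.

To pass to the trace norm, let $\tilde G$ be the resolvent with the coefficient $a-\mathrm it\gamma$, where $t>0$. This coefficient is again $\Lambda$-admissible, with $\Gamma+t\gamma$ in place of $\Gamma$. So (3.9) gives
$$\|gk\tilde GD_\gamma^*\|_{\rm HS}\le Ct^{-1/2}\Lambda^{\mathsf c}\|g\|_{L^2}\|k\|_* .$$
We insert $G=\tilde G-\mathrm itGD_\gamma^*D_\gamma\tilde G$ for the right-hand resolvent. By Lemma 3.1, $X_j$ is a sum of at most $Cd$ terms $kgk'$, with polynomials $k,k'$ of degree at most three and $\|g\|_{L^1}\le Cd^2r$. Splitting $g$ into two square roots, we find that
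$$\|D_\gamma GX_j\tilde GD_\gamma^*\|_{\rm tr}\le C(d\Lambda)^{\mathsf c}t^{-1/2}r.$$
The second term is at most
$$t\,\|D_\gamma GX_jGD_\gamma^*\|_{\rm HS}\,\|D_\gamma\tilde GD_\gamma^*\|_{\rm HS}\le C(d\Lambda)^{\mathsf c}t^{1/2}d^{-A/2}r.$$
We take $t=d^{A/2}$ and fix $A$ as a sufficiently large absolute number. Then
$$|\mathcal L(a^{\rm ro})-\mathcal L(a^{\rm sm})|\le C|\operatorname{Im}w|^{-\mathsf c}d^{-1}r. \tag{4.3}$$

*Step 2: increasing the damping.* Write $a^{\rm sm}=a_\infty Q+a'$. Here $a'$ is a sum of three bounded constant matrices, multiplied by scalar functions $g$ with $\|g\|_{L^1}+\|g\|^2_{L^2}\le Cr_1$. We follow the path $a=\tau a^{\rm sm}$, $0<\tau\le1$, along which $\Lambda=C/|\operatorname{Im}w|$. Differentiating the determinant gives
$$\mathcal L(a^{\rm sm})=\mathcal D-\int_0^1\operatorname{Tr}\big(Pa_\infty JG^0J^*P\big)\,d\tau,$$
$$\mathcal D=\int_0^1\Big(\operatorname{Tr}a'JGJ^*+\operatorname{Tr}Qa_\infty J(G-G^0)J^*\Big)d\tau. \tag{4.4}$$
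The symbols $J$ and $G^0$ depend on $\mu$ only through $\sqrt\mu\,p$. So $\mathcal L(a^{\rm sm})-\mathcal D$ is exactly proportional to $\mu^{-d/2}$, and it suffices to study $\mathcal D$.

By (3.5), the integrand in (4.4) equals $\sum_n(\mathcal J_n+\mathcal R_n)$, where
$$\mathcal J_n=\operatorname{Tr}a'JG_n\phi_nJ^*+\operatorname{Tr}Qa_\infty J(G_n-G_n^0)\phi_nJ^*,$$
$$\mathcal R_n=\operatorname{Tr}a^{\rm sm}JG_nJ^*[a,\phi_n]JGJ^* .$$

We first bound $\mathcal R_n$. By the Leibniz rule, $[a,\phi_n]$ is a sum of $n$ terms $\pm\pi'[a,\zeta_j]\pi''$, where one of the subproducts $\pi',\pi''$ is long. We have $|a^{\rm sm}|\le\Lambda\Gamma/\tau$ and, by (3.3) and (4.1), $\|\operatorname{osc}_ja\|_{L^1}\le C\tau j^2d^{-1/2}r_1$. Thus (3.6) and (3.9) give
$$|\mathcal R_n|\le\frac{C(n\Lambda)^{\mathsf c}}\tau\sum_{j\le n}\|\operatorname{osc}_ja\|_{L^1}\|J\pi'\|_*\|J\pi''\|_*\le C\Lambda^{\mathsf c}n^{-2}d^{-1/2}r_1. \tag{4.5}$$

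Next, we claim that
$$|\partial_\eta\mathcal J_n|\le C\Lambda^{\mathsf c}n^{-2}r_1. \tag{4.6}$$
We regard $\mathcal J_n$ as a function of $h_n$, $J$ and $\phi=\phi_n$, with the norm $\|\phi\|=\sup_e\|f_n^{1/8}(|\phi|+|\partial_e\phi|)\|_8$. Put $k=JG_n^0J^T$ and $\tilde a=\tau(a'-a_\infty P)$. The resolvent identity gives
$$J(G_n-G_n^0)\phi J^T=-k\tilde ak\phi+k\tilde a\,JG_nJ^T\,\tilde ak\phi .$$
On the balls in Lemma 3.3 we have $|G_n^0|\le Cn^2\sigma^{-1}f_n$. By (3.2) and Hölder's inequality,
$$[\![k]\!]\le Cn^{\mathsf c}\sigma^{-2},\qquad[\![k\phi]\!]\le Cn^{\mathsf c}\sigma^{-2}\|\phi\|,$$
where matrices are measured in the Hilbert–Schmidt norm. Since $QkP=Q[k,P]$, (2.3) and (2.4) imply
$$\|Qk\tilde aJf_n^{1/2}\|_{\rm HS}\le C[\![k]\!]\sqrt{r_1},\qquad\|Qk\tilde ak\phi Q\|_{\rm tr}\le C[\![k]\!]\,[\![k\phi]\!]\,r_1,$$
and likewise $\|f_n^{1/2}J^T\tilde ak\phi Q\|_{\rm HS}\le C[\![k\phi]\!]\sqrt{r_1}$. Together with (3.8), this yields $|\mathcal J_n|\le Cn^{\mathsf c}\sigma^{-5}\|\phi\|r_1$ on these balls.

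The derivative $\partial_\eta\mathcal J_n$ is the derivative with respect to $h_n$ in the direction $-\mathrm i\vartheta_nh'(E_\mu)$. We include this direction as a further variable. By Cauchy's estimate, the derivative satisfies the hypothesis of Lemma 3.3 with $\delta/2$ in place of $\delta$. Since $\phi_n$ is long, (4.6) follows.

Combining (4.5) and (4.6), we obtain
$$|\mathcal D(\eta)-\mathcal D(\eta_0)|\le C\Lambda^{\mathsf c}(\eta_0+d^{-1/2})\,r_1. \tag{4.7}$$

*Step 3: dilating the damped operator.* Let $\eta=\eta_0$. In $a^{\rm sm}$ we replace $\mu U_1$ by $U_1$, and in $\Gamma_1$ we replace $1_{\{b\neq1\}}$ by $|Q_1|$. This changes the coefficient by $Cr_1/d$ in $L^1$, and hence $\mathcal D$ by at most $Cr_1/(d\eta_0)$. The new coefficient $\bar a$ is Lipschitz and independent of $\mu$. It is a sum of three bounded constant matrices, multiplied by functions $g$ with $\|\nabla g\|_{L^1}\le Cr_1$.

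Let $\mathcal G(x,y)$ be the kernel of $JGJ^*$ for $a=\tau\bar a$. Then $\mu^{d/2}\mathcal G(x,x)$ is the value at $(0,0)$ of the corresponding kernel with $\mu=1$ and the coefficient $a(x+\sqrt\mu\,\cdot)$. The resolvent identity therefore gives
$$\partial_\mu\big(\mu^{d/2}\mathcal G(x,x)\big)=-\tfrac12\mu^{d/2-1}\int\mathcal G(x,y)\,\big((y-x)\cdot\nabla a(y)\big)\,\mathcal G(y,x)\,dy. \tag{4.8}$$

To estimate this integral, we use the norm
$$\|v\|_+^2=\eta\|f^{-1/2}v\|^2+\|Dv\|^2=-\operatorname{Im}\langle v,Tv\rangle.$$
Let $v=GJ^*\delta_y$, where squared norms are summed over the $d+2$ columns. Testing the equation with $v$ gives $\|v\|_+^2\le C\rho/\eta$, and the same holds for $G^*$.

In the region $|p|^2\ge2d$ we use the equation $(h-\mathrm i\eta h')v=J^*(\delta_y-aJv)$. There $h\ge ch'$, and $|p||J|f^{1/2}$ is exponentially small in $d$, both uniformly and in $\|\cdot\|_2$. Since $|a|\le Cd^2$, it follows that
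$$\big\||p|f^{-1/2}v\big\|\le C\Lambda\sqrt{d\rho}/\eta .$$
The function $v'=e\cdot(x-y)\,v$ solves $Tv'=\mathrm i(\partial_eJ^*)\delta_y-\mathrm i(\partial_eT)v$. Moreover, $\partial_eJ=\mathsf AJ$ with $|\mathsf A|\le C\sqrt d$. Testing with $v'$, we find $\|v'\|_+\le C\Lambda\sqrt{d\rho}\,\eta^{-3/2}$. Hence, for all $y$ and $e$,
$$\int\Gamma(x)\,|e\cdot(x-y)|\,|\mathcal G(x,y)|\,|\mathcal G(y,x)|\,dx\le C\Lambda\sqrt d\,\rho\,\eta^{-2}.$$

We insert (4.8) into (4.4) and use $\tau|\bar a|\le\Lambda\Gamma$, choosing $e$ parallel to $\nabla g(y)$ for each of the three functions $g$. This yields $|\partial_\mu(\mu^{d/2}\mathcal D)|\le C\Lambda^2\sqrt d\,\eta_0^{-2}r_1$. Since $\mu-1\le C/d$, the function $\mu^{d/2}\mathcal D(\eta_0)$ varies by at most $C\Lambda^2d^{-1/6}r_1$. Together with (4.3) and (4.7), this proves (4.2).

*Step 4: returning to the real axis.* The difference in (4.2) is holomorphic in $w$. Since $\eta>0$, it is continuous up to the real axis. Let $s_0=d^{-2\varepsilon}$, and let $\varphi$ be a fixed smooth probability density with compact support in $(0,1)$, rescaled to $(0,s_0)$. We apply Green's formula with an almost analytic extension of $\varphi$ of order larger than $\mathsf c$. This shows that the average of the difference over real $w$, with weight $\varphi$, is at most
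$$Cs_0^{-\mathsf c}d^{-1/6}r_1 .$$
We fix $\varepsilon$ so small that this is $o(r)$. The bound is uniform in $\eta\le\eta_0$.

Let $\mu=d/(d-u)$, so that $E_\mu=\mu(E+u)$. For real $w=s\ge0$ and $a=a^{\rm ro}$ we have $f^{1/2}Tf^{1/2}=f^{1/2}\mathcal A_{\mu,s}f^{1/2}-\mathrm i\eta$, where
$$\mathcal A_{\mu,s}=\mu(\mathfrak a+ub)+\big(h(E_\mu)-E_\mu\big)+\kappa(1-b)+sJ^*\Gamma_1J .$$
The self-adjoint operator $f^{1/2}\mathcal A_{\mu,s}f^{1/2}$ is a trace class perturbation of a strictly positive multiplier. By Krein's formula [Yaf92, Chapter 8], $\pi^{-1}\operatorname{Im}\mathcal L$ is the Poisson integral of the spectral shift function at the point $\mathrm i\eta$. Below the spectrum of the multiplier, this function is minus the eigenvalue counting function. So as $\eta\to0$, the quantity $-\pi^{-1}\operatorname{Im}\mathcal L$ converges boundedly to the number of negative eigenvalues plus half the dimension of the kernel.

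For $\mu=1$ this limit is at most $N_\chi$. Indeed, $\mathcal A_{1,s}[v]\le0$ implies $\mathfrak a[v]\le-\kappa\int(1-b)|v|^2dx$, so that $\chi v|_\Omega=0$ only if $v=0$.

For general $\mu$, we have $h(E_\mu)=E_\mu$ on $\operatorname{Ran}\Pi_{K+1}$. Moreover, $J$ is a bounded constant matrix times its value at $\mu=1$. With $\Gamma_0=Cs_0\Gamma_1$ it follows that $\mathcal A_{\mu,s}\le\mu(\mathfrak a+ub+\mathfrak p)$ on $\mathcal X$ for $s\le s_0$. Hence the limit is at least $\dim\mathcal X$.

We conclude that $N_\chi\ge\mu^{d/2}\dim\mathcal X-o(r)$. By (4.1) and $s_0r_1=d^{-\varepsilon}r$, the function $\Gamma_0$ has the required properties. ∎

## Appendix A. Moments and capture probabilities

*Proof of (2.5).* The ball $\{E\le t\}$ has radius $R\sqrt d$ with $R^2=1+t/d$, and measure $R^d\le e^{t/2}$. For a uniformly distributed point $p$ of this ball, the even moments of $e\cdot p/R$ are at most the Gaussian ones, and
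$$\mathbb P\big(d-|p|^2/R^2>s\big)\le e^{-s/2},\qquad\mathbb P\big(|p-(e\cdot p)e|\le sR\sqrt d\big)\le C\sqrt d\,s^{d-1}.$$
This gives the first bound. The set in the second bound lies in a ball of squared radius $d+t-|q|^2/4$. ∎

**Lemma A.1.** *For $d\ge d(l)$ and every realization, $\int(f+f_n)(W_e+|J|)^l\,d\bar p\le C_l$. A given index captures $p$ with probability at least $cW_e(p)^{-11}$, for any $e$. With $e=q/|q|$, it captures $(p+q,p)$ with probability at least*
$$c\,(1+\sqrt d/|q|)^{-11}\big(W_e(p)W_e(p+q)\big)^{-22}.$$

*Proof.* Since $|Sp|^2=\sum s_i^2(e_i\cdot p)^2$ with $\sum s_i^2\le5$, it suffices to bound the moments of $W_e$. The function $1/h'$ is an average of the functions $1_{(-\infty,t]}$, $t\ge0$, with density at most $Ce^{-t}$. So the bound for $f$ follows from (2.5).

For $f_n$, write $p=(y,z)\in\mathbb R^2\times\mathbb R^{d-2}$ with $y=O_np$. Then $W_e(p)\le C\langle y\rangle^2W_{e'}(z)$, where $e'$ is parallel to the second component of $e$. We repeat the argument in the variable $z$ and use $\omega_{d-2}d^{(d-2)/2}=\omega_dd^{d/2}/(2\pi)$.

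The restriction of $\sqrt d\,O_n$ to a fixed plane is a $2\times2$ matrix $Z$ with density proportional to $\det(1-Z^TZ/d)^{(d-5)/2}$ on $\{|Z|<\sqrt d\}$, see [DEL92]. For large $d$ this density is at least an absolute constant on $\{|Z|\le1\}$.

Let $\mathsf B$ be the matrix whose columns are the coordinates of $p/\sqrt d$ and $p'/\sqrt d$ in an orthonormal basis of their span. The pair is captured if $\ell_nZ\mathsf B\in\mathsf D\times\mathsf D'$. Given $\ell_n\ge2|\mathsf B^{-1}|$, this has probability at least $c\ell_n^{-4}|\det\mathsf B|^{-2}$. The total probability is therefore at least $c(|\mathsf B|+|\mathsf B^{-1}|)^{-11}$.

For a single point we take $p'\perp p$ of the same length. For the pair $(p+q,p)$ we use
$$|\mathsf B|\le CW_e(p)W_e(p+q),\qquad|\mathsf B^{-1}|=\frac{|\mathsf B|}{|\det\mathsf B|},\qquad|\det\mathsf B|=\frac{|q|\,|p-(e\cdot p)e|}d .\qquad∎$$

## Appendix B. Proof of Lemma 3.1

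*Step 1.* Let $s\in\{1+1/\log d,\,2\}$, with dual exponent $s'$. We have $\nabla e^{t\Delta}g=(2t)^{-1/2}\mathbb E[\mathsf z\,g(\cdot+\sqrt{2t}\,\mathsf z)]$. Hölder's inequality, applied in the direction of the gradient, gives
$$|\nabla e^{t\Delta}g|\le\sqrt{s'/t}\,\big(e^{t\Delta}|g-g_0|^s\big)^{1/s}$$
for any constant $g_0$, and likewise with $s$ and $s'$ exchanged. So $\nabla e^{t\Delta}$ and, by duality, $e^{t\Delta}\operatorname{div}$ have norm at most $C\sqrt{\log d/t}$ on $L^s$. Choosing $g_0=P(x)$ at the point $x$ and using (2.1), we also get $\|\nabla e^{t\Delta}P\|^s_{L^s}\le Cr\log d/t$ for $t\le1$.

Put $\mathcal S_t=1-(1-e^{t\Delta})^m$ with an integer $m\ge10A/\varepsilon$, and let $t=d^{-\varepsilon/10}$. Let $(a,a_0)$ be either $(b,P)$ or $(U,0)$, and put $\bar a=\mathcal S_ta$. By (2.6) and the above bounds,
$$\|\bar a-a_0\|_{L^s}^s+\|\nabla\bar a\|^s_{L^s}\le Cr_1. \tag{B.1}$$

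*Step 2.* Let $\delta=d^{-5A}$. Choose a $2$-Lipschitz function $\Theta$ which equals $0$ on $[-\delta,\delta]$, equals $1$ on $[1-\delta,1+\delta]$, and satisfies $|\Theta(y)-y|\le\min\{\delta,|y|,|y-1|\}$. Put $a'=\Theta(\bar a)$.

Both $a'-a_0$ and $\nabla a'$ vanish almost everywhere outside the set $\{|\bar a-a_0|>\delta\}$, which has measure at most $C\delta^{-s}r_1$. For $s=1+1/\log d$ we have $\delta^{1-s}=e^{5A}$. Hence (B.1) and Hölder's inequality give
$$\|a'-a_0\|_{L^1}+\|a'-a_0\|_{L^2}^2+\|\nabla a'\|_{L^1}\le Cr_1,\qquad\|a'-\bar a\|_{L^2}^2\le C\delta^{1/2}r_1\le Cd^{-2A}r.$$

*Step 3.* Put $a_1=a'+\mathcal S_{d^2}(a-a')$. This defines $Q_1=1-a_1$ in the first case and $U_1=a_1$ in the second. We can write
$$U=\tfrac12\Delta(b-e^\Delta P)+\operatorname{div}\big(\tfrac12\nabla e^\Delta P-\beta\big)+U_0,$$
where the three functions have $L^1$ norm at most $C\sqrt d\,r$. On $L^1$, a gradient or divergence combined with $e^{d^2\Delta/4}$ has norm at most $Cd^{-1/2}$. Together with Step 2 and Plancherel's theorem, this gives the stated $L^1$ and $L^2$ bounds. The uniform bound follows from $\|\Delta e^{t\Delta}\|_{L^\infty\to L^\infty}\le Cd/t$.

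Finally, $a-a_1=(1-e^{d^2\Delta})^m(a-a')$. The square of this multiplier, times $1+|q|^{-A}$, is at most $2d^A$. Moreover,
$$\int|\widehat{a-\bar a}|^2\langle q\rangle^{-4m-4}dq\le Ct^{2m}r\le Cd^{-2A}r.$$
With Step 2 this proves (3.1). The last assertion follows from the above representation of $U$, because
$$\partial_j\Delta^{-1}(1-e^{d^2\Delta})=-\int_0^{d^2}\partial_je^{\tau\Delta}\,d\tau$$
has norm at most $Cd$ on $L^1$. ∎
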